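# The correlation of longest increasing and decreasing subsequences, and of maximal crossings and nestings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the lengths of the longest increasing and decreasing subsequences of a uniform permutation of $n$ integers depend on each other. They are negatively correlated for every $n$. We find the leading correction to independence, and show that their covariance tends to $-3/4$. For the maximal crossing and nesting of a uniform perfect matching we prove that the covariance tends to $-1/4$. This settles a problem left open by Baik and Jenkins, whose Poissonized covariance tends to $+1/4$. The asymptotic results follow Bornemann in replacing de-Poissonization by monotonicity with analytic de-Poissonization. We prove the required growth conditions in the complex plane, so all results are unconditional.

## 1. Introduction

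Let $L_n$ and $D_n$ be the lengths of the longest increasing and the longest decreasing subsequences of a uniform permutation of $\{1,\dots,n\}$. By the Erdős–Szekeres inequality $L_nD_n\ge n$, they cannot both be small.

A similar pair belongs to a uniform perfect matching of $\{1,\dots,2n\}$, drawn as $n$ arcs above a line. Here $\mathrm{cr}_n$ is the largest number of pairwise crossing arcs and $\mathrm{ne}_n$ the largest number of pairwise nested arcs. This paper is about the dependence within each of the two pairs.

### Prior work

*Limit laws.* Baik, Deift and Johansson [1] proved that $L_n$ fluctuates around $2\sqrt n$ on the scale $n^{1/6}$, with the GUE Tracy–Widom law as limit. The asymptotic independence of $L_n$ and $D_n$ goes back to the analysis of the Plancherel measure in [7, 16]. Chen, Deng, Du, Stanley and Yan [10] showed that the joint law of $(\mathrm{cr}_n,\mathrm{ne}_n)$ is symmetric. By Baik and Rains [3], its marginals have GOE Tracy–Widom fluctuations around $\sqrt{2n}$.

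*The sign of the dependence.* The probabilistic counterpart of the Erdős–Szekeres inequality is

$$\mathbb P(L_n\le k,\ D_n\le l)\le \mathbb P(L_n\le k)\,\mathbb P(D_n\le l).\tag{1.1}$$

We recall this as a conjecture from the literature of the 1990s (cf. [17, 19]), though we have not traced its origin, and we know of no proof. The recent papers [14, 20] address a different question at fixed $n$, the log-concavity of the law of $L_n$.

*Poissonization.* Let $\mathrm{cr}(t)$ and $\mathrm{ne}(t)$ refer to a matching whose number of arcs is Poisson with mean $t^2/2$. By Riemann–Hilbert analysis, Baik and Jenkins [2, Thm. 1.1 and its corollary] found the first correction to their independence, and obtained

$$\operatorname{Cov}\big(\mathrm{cr}(t),\mathrm{ne}(t)\big)=\tfrac14+O(t^{-1/3})\qquad(t\to\infty).\tag{1.2}$$

For matchings of fixed size their data show a *negative* covariance, whose asymptotics remained open. The obstacle is that de-Poissonization by monotonicity [13] costs $O(n^{-1/6}\sqrt{\log n})$ in the distribution function [2, §9]. The effect to be measured is only of order $n^{-1/3}$.

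*Analytic de-Poissonization.* For the law of $L_n$ alone, Bornemann [6] overcame the same obstacle with the expansion of Jacquet and Szpankowski [12],

$$a_n=P(n)-\frac n2P''(n)+\cdots,\qquad P(z)=e^{-z}\sum_{m\ge0}a_m\frac{z^m}{m!}.\tag{1.3}$$

Its Tauberian conditions are bounds on $P$ in the complex plane. In [6] they are deduced from a hypothesis on the zeros of $P$.

### The new findings

We carry this idea over to joint laws. Thm. 4.1 states that, uniformly in $k,l$ and for every $\varepsilon>0$,

$$\mathbb P(L_n\le k,D_n\le l)=\mathbb P(L_n\le k)\mathbb P(D_n\le l)-\tfrac34\,\mathbb P(L_n=k)\mathbb P(D_n=l)+O(n^{-1/2+\varepsilon}).$$

Thms. 4.1 and 6.1 give

$$\operatorname{Cov}(L_n,D_n)=-\tfrac34+O(n^{-1/6+\varepsilon}),\qquad \operatorname{Cov}(\mathrm{cr}_n,\mathrm{ne}_n)=-\tfrac14+O(n^{-1/6+\varepsilon}).$$

In both models the Poissonized covariance tends to $1/4$. If the means grow like $c\sqrt n$, the second term of (1.3) subtracts $c^2/4$, and this reverses the sign. A separate, elementary argument proves (1.1) for all $n,k,l$ (Thm. 2.1).

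Most of the work goes into the Tauberian conditions. For permutations we truncate an inclusion–exclusion series before Poissonizing. For matchings we use the positivity of a spectral measure far from the real axis, and a zero-free region close to it.

### Organization of the paper

Part I treats permutations. Sect. 2 proves (1.1), Sect. 3 collects estimates for both models, and Sect. 4 expands the joint law. Part II treats matchings: Sect. 5 bounds the generating function and Sect. 6 evaluates the covariance. Appendix A contains the de-Poissonization theorem.

We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le C_\varepsilon n^\varepsilon Y$ for every $\varepsilon>0$. A quantity is *negligible* if it is $O(n^{-A})$ for every $A$. All estimates are for large $n$ and uniform in the stated ranges of the other parameters. The trace norm is $\|\cdot\|_1$.

# Part I: Permutations

## 2. Negative Correlation for Every Size

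For a partition $\lambda$ put $S_r(\lambda)=\lambda_1+\dots+\lambda_r$. Among partitions of equal size, the dominance order $\lambda\trianglelefteq\mu$ means that $S_r(\lambda)\le S_r(\mu)$ for all $r$. By Schensted's theorem, $(L_n,D_n)$ has the law of $(\lambda_1,\lambda_1')$ under the Plancherel measure $(\dim\lambda)^2/n!$.

**Theorem 2.1.** *Under the Plancherel measure on partitions of $n$, any two functions that increase in the dominance order have non-negative covariance. In particular, (1.1) holds for all $n,k,l$, and $\operatorname{Cov}(L_n,D_n)<0$ for $n\ge2$.*

The proof shows that adding a box is a monotone operation. The corresponding fact for removing a box is due to Bufetov and Gorin [9].

*Proof.* The Plancherel measures are the marginals of the Markov chain that passes from $\lambda\vdash m$ to a partition $\nu$ with one more box with probability $\dim\nu/((m+1)\dim\lambda)$. Take $N>m$ and $x_i=\lambda_i+N-i$ for $i\le N$. Since $\dim\lambda/m!=\prod_{i<j}(x_i-x_j)/\prod_i x_i!$, the box goes into row $i$ with probability

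$$p_i(\lambda)=\frac1{x_i+1}\prod_{j\ne i}\Big(1+\frac1{x_i-x_j}\Big).$$

All factors here are non-negative. For $0<u\le1$, let $\Phi(\lambda,u)$ arise by adding a box to the first row $r$ with $p_1+\dots+p_r\ge u$. Then

$$S_r(\Phi(\lambda,u))=S_r(\lambda)+\mathbf 1\{u\le p_1(\lambda)+\dots+p_r(\lambda)\}.\tag{2.1}$$

So $\Phi$ decreases in $u$. We claim that it increases in $\lambda$.

The dominance order is generated by moves of single boxes. We may thus assume that the partition $\mu$ arises from $\lambda$ by moving a box from row $b$ to row $a<b$. This spreads $(x_a,x_b)$ to $(x_a+1,x_b-1)$. As $1+1/y$ is log-convex for $y>0$, we get $p_i(\mu)\ge p_i(\lambda)$ for $i<a$. As $1-1/y$ is log-concave for $y\ge1$, we get $p_i(\mu)\le p_i(\lambda)$ for $i>b$.

Hence $\sum_{i\le r}p_i(\mu)\ge\sum_{i\le r}p_i(\lambda)$ if $r<a$ or $r\ge b$. For the other $r$ we have $S_r(\mu)=S_r(\lambda)+1$. In either case (2.1) gives $S_r(\Phi(\mu,u))\ge S_r(\Phi(\lambda,u))$, which is the claim.

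Iterating $\Phi$ represents a Plancherel partition as a coordinatewise decreasing function of $n$ independent uniform variables. Harris's inequality [11] now proves the first assertion. Since $\lambda_1$ increases and $\lambda_1'$ decreases in the dominance order, (1.1) follows. Finally, in Hoeffding's formula

$$\operatorname{Cov}(L_n,D_n)=\sum_{k,l=1}^n\Big(\mathbb P(L_n\le k,D_n\le l)-\mathbb P(L_n\le k)\mathbb P(D_n\le l)\Big)\tag{2.2}$$

no term is positive, and the term $k=l=1$ is negative for $n\ge2$. ∎

## 3. Hankel Matrices of Bessel Functions

Let $L(w)$ and $D(w)$ refer to a permutation whose size is Poisson with mean $w^2$. On $\ell^2(\mathbb N_0)$ define

$$H_m(w)=\big(J_{m+a+b}(2w)\big)_{a,b\ge0},\qquad j_m(w)=\big(J_{m+a}(2w)\big)_{a\ge0}.$$

The marginals of the two Poissonized models are

$$\mathbb P(L(w)\le k)=\det\big(I-H_{k+1}(w)^2\big),\qquad \mathbb P(\mathrm{cr}(t)\le k)=\det\big(I-H_{2k+2}(t)\big).\tag{3.1}$$

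The first formula is in [7]. The second is an identity of Basor–Ehrhardt type [4], and we recall its derivation.

By [3, 10], $e^{t^2/2}\mathbb P(\mathrm{cr}(t)\le k)$ is the $k$th leading minor of $M(b)=(b_{i-j}-b_{i+j})_{i,j\ge1}$, formed from the Laurent coefficients of $b=e^{t(\zeta+1/\zeta)}$. This matrix represents convolution on odd sequences, so $M(b)^{-1}=M(1/b)$. If $T$ is the lower triangular Toeplitz matrix of $e^{t\zeta}$, then

$$T^{\mathsf T}M(1/b)\,T=I-\big((-1)^{i+j}J_{i+j}(2t)\big)_{i,j\ge1}.$$

The inverse of this matrix has the same leading minors as $M(b)$. Jacobi's theorem on complementary minors gives (3.1) up to a factor independent of $k$. Letting $k\to\infty$ shows that the factor is $1$.

### 3.1. Norm bounds

In this section $v$ is $\sqrt n$ or $\sqrt{2n}$, and $w$ is complex with $|w-v|\le2\log^2n$.

Put $g_m(\zeta)=e^{w(\zeta-1/\zeta)}\zeta^{-m}$. Then $J_m(2w)$ is the mean of $g_m$ over any circle $\zeta=e^{h+i\theta}$, $|\theta|\le\pi$. For a Laurent polynomial $\varphi$, let $H_m[\varphi]$ and $j_m[\varphi]$ have as entries the means of $\varphi g_m\zeta^{-a-b}$ and of $\varphi g_m\zeta^{-a}$. Differentiation in $w$ multiplies $\varphi$ by $\zeta-1/\zeta$. The shift $m\mapsto m+1$ multiplies it by $1/\zeta$.

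**Lemma 3.1.** *Let $1\le\Lambda\le n^{1/30}$, $h=v^{-1/3}/\Lambda$, $\sigma=v^{-1/3}\Lambda^{1/2}$ and $m\ge2v-9/h$. If $\varphi$ is fixed and vanishes to order $p\ge0$ at $1$, then*

$$\|H_m[\varphi]\|_1\le C\Lambda^{3/2}\sigma^pe^{-(m-2v)_+h},\qquad \|j_m[\varphi]\|\le Ch^{-1/2}\sigma^{p+1}.$$

*Moreover, $\|H_m\|\le C$ and $\|(aJ_{m+a}(2w))_{a\ge0}\|\le Ch^{-3/2}\sigma$.*

*Proof.* On the circle $|\zeta|=e^h$,

$$\log|g_m|=2\operatorname{Re}w\,\sinh h\cos\theta-2\operatorname{Im}w\,\cosh h\sin\theta-mh.$$

We have $vh=\sigma^{-2}$, $vh^3\le1$, $h\le\sigma$ and $|w-v|\sigma=o(1)$. Therefore

$$|g_m|\le C\exp\big(-(m-2v)_+h-c\theta^2/\sigma^2\big).$$

The vector $e_\zeta=(\zeta^{-a})_{a\ge0}$ has norm $O(h^{-1/2})$, and $(a\zeta^{-a})_{a\ge0}$ has norm $O(h^{-3/2})$. Now $H_m[\varphi]$ is the mean of the rank one matrices $\varphi g_m\,e_\zeta e_\zeta^{\mathsf T}$, and $|\varphi|\le C(h+|\theta|)^p$. Integration over $\theta$ gives the trace norm bound, because $\sigma/h=\Lambda^{3/2}$. The vector bounds follow in the same way.

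Finally, $H_m$ is a Hankel matrix with the bounded symbol $g_m(e^{h+i\theta})$, multiplied on both sides by $\operatorname{diag}(e^{-ha})$. This bounds $\|H_m\|$. ∎

Unless stated otherwise we take $\Lambda=\sqrt{\log n}$. Then $\|H_m\|_1$ and $\|H_m^2\|_1$ are $O((\log n)^{3/4})$.

**Lemma 3.2.** *Let $\Psi_m(w)$ be $\det(I-H_m)$ or $\det(I-H_m^2)$. For $m\ge2v-8v^{1/3}\sqrt{\log n}$, $0\le p\le3$ and integers $|d|\le2$,*

$$\Psi_m^{(p)}\prec n^{-p/6},\qquad \Psi_{m+d}-\Psi_m=-\frac d2\Psi_m'+O_\prec(n^{-1/3}).$$

*Proof.* Both determinants are analytic functions of $H$ in trace norm. Since $|\det(I+A)|\le e^{\|A\|_1}$, they are $\prec1$ on the ball of radius $1$ about $H_m$. By Cauchy's estimates, so are their derivatives of any fixed order on the ball of radius $1/2$.

Lemma 3.1 gives $\|\partial_w^pH_m\|_1\prec n^{-p/6}$ and

$$\big\|H_{m+d}-H_m+\tfrac d2\partial_wH_m\big\|_1\prec n^{-1/3},$$

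because $\zeta^{-d}-1+\frac d2(\zeta-1/\zeta)$ vanishes to second order at $1$. Now apply the chain rule and Taylor's formula. ∎

### 3.2. Tails

For permutations take $v=\sqrt n$ and $\kappa=2v$. For matchings take $v=\sqrt{2n}$ and $\kappa=v$. In both cases put

$$k_-=\big\lfloor\kappa-v^{1/3}\sqrt{\log n}\big\rfloor,\qquad k_+=\big\lceil\kappa+v^{1/3}\log^2n\big\rceil.$$

**Lemma 3.3.** *For real $w,t$ within $2\log^2n$ of the respective $v$, the variables $L(w)$, $D(w)$, $\mathrm{cr}(t)$ and $\mathrm{ne}(t)$ lie in $(k_-,k_+]$ except with negligible probability. The same holds for $L_n$, $D_n$, $\mathrm{cr}_n$ and $\mathrm{ne}_n$.*

*Proof.* The upper tails follow from (3.1) and Lemma 3.1 with $\Lambda=1$. By [1, Lemma 7.1], there are constants such that

$$\mathbb P\big(L(w)\le2w-sw^{1/3}\big)\le Ce^{-cs^3}\qquad(s_0\le s\le cw^{2/3}).$$

This gives the lower tail for permutations.

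Next, cut a Poisson process of intensity $t^2$ in the unit square along the antidiagonal. Read a point $(x,y)$ with $x+y<1$ as the arc $(x,1-y)$. Increasing chains then become nestings, and the other triangle is treated by symmetry. So $L(t)$ is at most the sum of two independent copies of $\mathrm{ne}(t)$, and $\mathbb P(\mathrm{ne}(t)\le k)^2\le\mathbb P(L(t)\le2k)$. This gives the lower tail for matchings.

For fixed size, note that a Poisson variable of mean $n$ equals $n$ with probability at least $c/\sqrt n$. ∎

## 4. De-Poissonization and the Joint Length Distribution

**Theorem 4.1.** *Uniformly in all integers $k,l$,*

$$\mathbb P(L_n\le k,D_n\le l)-\mathbb P(L_n\le k)\mathbb P(D_n\le l)=-\tfrac34\,\mathbb P(L_n=k)\mathbb P(D_n=l)+O_\prec(n^{-1/2}).\tag{4.1}$$

*Moreover, $\operatorname{Cov}(L_n,D_n)=-\frac34+O_\prec(n^{-1/6})$.*

The proof takes the rest of this section. Let $v=\sqrt n$ and $k_-\le k,l\le k_+$, and write $G_k(w)=\det(I-H_{k+1}^2)$.

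### 4.1. The Poissonized law

By [7, Thm. 2 and Prop. 2.9], under the Poissonized Plancherel measure the set $\{\lambda_i-i\}$ is a determinantal process with kernel

$$\sum_{s\ge1}J_{x+s}J_{y+s}=w\,\frac{J_xJ_{y+1}-J_{x+1}J_y}{x-y},\qquad J_x=J_x(2w).$$

Let $Z$ count its points in $[k,\infty)$ and its holes in $(-\infty,-l-1]$. Then $Z=0$ exactly when $\lambda_1\le k$ and $\lambda_1'\le l$.

Index these sites as $k+a$ and $-l-1-b$. Exchange points and holes on the second set [7, §A.3], and use $J_{-x}=(-1)^xJ_x$ and $\sum_{s\in\mathbb Z}J_{x+s}J_{y+s}=\delta_{xy}$. After a conjugation by signs, $Z$ counts the points of the determinantal process with kernel

$$K=\begin{pmatrix}H_{k+1}^2&B\\-B^{\mathsf T}&H_{l+1}^2\end{pmatrix},\qquad B_{ab}=w\,\frac{J_{k+a}J_{l+b}+J_{k+1+a}J_{l+1+b}}{k+l+1+a+b}.$$

In particular, $\mathbb E\binom Zr=\operatorname{tr}\wedge^rK$. We approximate $B$ by a matrix of rank one, as is done for the extreme eigenvalues of GUE in [5].

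**Lemma 4.1.** *For complex $w$ with $|w-v|\le2\log^2n$ we have $\|K\|_1=O((\log n)^{3/4})$. For real $w$ in this range,*

$$\det(I-K)=G_kG_l+\tfrac1{16}G_k'G_l'+O_\prec(n^{-1/2}).$$

*Proof.* With $E_s=\operatorname{diag}(e^{-sa})$,

$$B=w\int_0^\infty e^{-s(k+l+1)}E_s\big(j_kj_l^{\mathsf T}+j_{k+1}j_{l+1}^{\mathsf T}\big)E_s\,ds.$$

Lemma 3.1 gives

$$\|j_m\|\prec n^{-1/12},\qquad \|j_{m+1}-j_m\|\prec n^{-1/4},\qquad \|(I-E_s)j_m\|\prec sn^{1/12}.$$

Replacing $E_s$ by $I$ therefore costs $O_\prec(n^{-1/2})$ in trace norm. Since $w/(k+l+1)=\frac14+O_\prec(n^{-1/3})$, we obtain

$$\|B-B_0\|_1\prec n^{-1/3},\qquad B_0=\tfrac12j_{k+1}j_{l+1}^{\mathsf T},\qquad \|B_0\|_1\prec n^{-1/6}.$$

This proves the bound on $K$.

As a function of $B$, the determinant is analytic, even, and $\prec1$ on the unit ball. Its derivative at $B$ is thus $O_\prec(\|B\|_1)$ for $\|B\|_1\le1/2$. Replacing $B$ by $B_0$ changes it by $O_\prec(n^{-1/2})$.

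For real $w$ we have $G_k>0$, and we put $u_k=j_{k+1}^{\mathsf T}(I-H_{k+1}^2)^{-1}j_{k+1}$. By taking a Schur complement, the determinant with $B_0$ equals $G_kG_l(1+u_ku_l/4)$. Finally, $H_{k+2}^2=H_{k+1}^2-j_{k+1}j_{k+1}^{\mathsf T}$ and Lemma 3.2 give

$$G_ku_k=G_{k+1}-G_k=-\tfrac12G_k'+O_\prec(n^{-1/3}).\qquad∎$$

### 4.2. The Tauberian conditions

Let $M=\lceil\log n\rceil$. Let $a_m$ be the expectation of $\sum_{r<M}(-1)^r\binom Zr$ under the Plancherel measure of size $m$. Bonferroni's inequalities, and conditioning on the size, give

$$\big|a_n-\mathbb P(L_n\le k,D_n\le l)\big|\le C\sqrt n\,\operatorname{tr}\wedge^MK(v)\le C\sqrt n\,\frac{\|K(v)\|_1^M}{M!}.$$

This is negligible by Lemma 4.1.

The Poisson generating function of $(a_m)$ at $z=w^2$ is

$$Q(w)=\sum_{r<M}(-1)^r\operatorname{tr}\wedge^rK(w).$$

The identity extends from $w>0$ to all complex $w$. Indeed, the classical bound

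$$|J_m(2w)|\le e^{2|\operatorname{Im}w|}\min(1,|w|^m/m!)$$

shows that $K$ is entire in trace norm. Summing the absolute values of the entries also gives $\|K(w)\|_1\le Cn^2e^{4|\operatorname{Im}w|}$ for $|w|=v$. On that circle, therefore,

$$|Q(w)|\le M\big(Cn^2e^{4|\operatorname{Im}w|}\big)^M\le e^{(\operatorname{Im}w)^2}\qquad\text{if }|\operatorname{Im}w|\ge\log^2n.$$

The rest of the right half of the circle lies in the disk $|w-v|\le2\log^2n$. There $|Q|\le e^{\|K\|_1}\prec1$, and $Q-\det(I-K)$ is negligible. Thus $Q$ satisfies conditions (I) and (O) of Thm. A.1.

### 4.3. Proof of Theorem 4.1

By Lemmas 3.2 and 4.1, condition (R) holds with $\delta=1/2$. For $q$ we take the quadratic Taylor polynomial of $G_kG_l$ at $v$, plus the constant $G_k'(v)G_l'(v)/16$. With all functions evaluated at $v$, Thm. A.1 yields

$$\mathbb P(L_n\le k,D_n\le l)=G_kG_l+\tfrac1{16}G_k'G_l'-\tfrac18(G_kG_l)''+O_\prec(n^{-1/2}).$$

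The same argument with the single block $H_{k+1}^2$ in place of $K$ yields

$$\mathbb P(L_n\le k)=G_k-\tfrac18G_k''+O_\prec(n^{-1/2}).$$

Since $G_k''\prec n^{-1/3}$, the left side of (4.1) equals $-\frac3{16}G_k'G_l'+O_\prec(n^{-1/2})$. For $k>k_-$, Lemma 3.2 also gives

$$\mathbb P(L_n=k)=-\tfrac12G_k'+O_\prec(n^{-1/3}),\qquad G_k'\prec n^{-1/6}.$$

This proves (4.1) for $k,l\in(k_-,k_+]$.

For all other pairs, the left side of (4.1) and the main term on its right are negligible by Lemma 3.3. Now sum in (2.2). Only $O_\prec(n^{1/3})$ pairs have a non-negligible error, and the main terms add up to $-3/4$. ∎

# Part II: Matchings

## 5. The Generating Function in the Complex Plane

From now on $v=\sqrt{2n}$, and $k_\pm$ refer to matchings. Define the entire function

$$f_{k,l}(t)=\sum_{m\ge0}\mathbb P(\mathrm{cr}_m\le k,\ \mathrm{ne}_m\le l)\frac{(t^2/2)^m}{m!}.$$

**Theorem 5.1.**

(a) *For all $k,l\ge1$ and all complex $t$, we have $|e^{-t^2/2}f_{k,l}(t)|\le e^{(\operatorname{Im}t)^2/2}$.*

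(b) *If $k_-\le k,l\le k_+$ and $|t-v|\le2(\log n)^{3/4}$, then $0<|e^{-t^2/2}f_{k,l}(t)|\le2$ for large $n$.*

Part (a) is proved in Sect. 5.1 and part (b) in Sects. 5.2 and 5.3.

### 5.1. Positivity

By [10], matchings with $m$ arcs correspond to closed walks of length $2m$ from $\emptyset$ in Young's lattice. The maximal crossing and nesting are the largest numbers of rows and of columns along the walk. Let $\mathcal A$ be the adjacency matrix of the diagrams inside a $k\times l$ rectangle. Then

$$f_{k,l}(t)=(e^{t\mathcal A})_{\emptyset\emptyset}=\int e^{tx}\,d\nu(x),$$

where $\nu$ is a spectral measure of $\mathcal A$, and so is positive. Hence $|f_{k,l}(t)|\le f_{k,l}(\operatorname{Re}t)\le e^{(\operatorname{Re}t)^2/2}$, which is part (a).

A diagram in the rectangle is a set of $k$ particles on a path with $k+l$ vertices. Let $A$ be the adjacency matrix of this path. Then $e^{t\mathcal A}$ is the $k$th exterior power of $e^{tA}$, and $f_{k,l}(t)$ is the $k$th leading minor of $e^{tA}$.

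Put $N=k+l+1$. For real $t$, let $\mu_t$ give mass $e^{t(\zeta+1/\zeta)}/(2N)$ to each $2N$th root of unity $\zeta$. Diagonalizing $A$ gives, as in [10],

$$f_{k,l}(t)=\det(c_{a-b}-c_{a+b})_{a,b=1}^k,\qquad c_j=\int\zeta^j\,d\mu_t.\tag{5.1}$$

This is the Gram determinant of the functions $(\zeta^a-\zeta^{-a})/\sqrt2$, $1\le a\le k$, in $L^2(\mu_t)$.

### 5.2. Small Verblunsky coefficients

Let $k_-\le k,l\le k_+$, and let $t$ be real with $|t-v|\le2(\log n)^{3/4}$. As in [2], we use the orthonormal polynomials $\phi_m$ of $\mu_t$. They are real, and so are the Verblunsky coefficients $\alpha_m$. Write $\phi_m^*(\zeta)=\zeta^m\phi_m(1/\zeta)$ and $T_m=\det(c_{a-b})_{a,b=1}^m$. For $1\le m\le2N-2$ we have the standard relations [18, §1.5]

$$\zeta\phi_m=\sqrt{1-\alpha_m^2}\,\phi_{m+1}+\alpha_m\phi_m^*,\qquad \frac{T_{m+1}T_{m-1}}{T_m^2}=1-\alpha_{m-1}^2.\tag{5.2}$$

**Lemma 5.1.** *Let $R=\lfloor n^{1/5}\rfloor$. Then $\alpha_m=O(n^{-1/20})$ for $|m-2k|\le R$.*

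*Proof.* By (5.2), the function $\tau(m)=\log T_m-t^2$ is concave. We bound it from both sides.

*Upper bound.* On functions of $m$ roots of unity, use the inner product given by summation with weight $1/(m!(2N)^m)$. The alternant $\Delta_x=\det(\zeta_i^{x_j})$ vanishes if two of the $x_j$ are congruent modulo $2N$. Otherwise it has norm one, and alternants with different sets of residues are orthogonal. With $\rho=(m-1,\dots,0)$ and $p=\zeta_1+\dots+\zeta_m$, Andréief's identity reads $T_m=\|e^{tp}\Delta_\rho\|^2$.

Apply $p\Delta_x=\sum_i\Delta_{x+e_i}$ repeatedly, and discard vanishing terms after each step. This gives

$$p^r\Delta_\rho=\sum_{\lambda\vdash r}d_\lambda\Delta_{\lambda+\rho},\qquad 0\le d_\lambda\le\dim\lambda,$$

where every $x=\lambda+\rho$ that occurs satisfies $x_1>\dots>x_m>x_1-2N$. Two such vectors with the same set of residues differ by a power of the shift $x\mapsto(x_m+2N,x_1,\dots,x_{m-1})$. This shift changes the sum of the entries, so the alternants that occur are orthonormal. Thus $\|p^r\Delta_\rho\|^2\le r!$, and by Cauchy–Schwarz

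$$T_m\le\Big(\sum_r\frac{t^r}{\sqrt{r!}}\Big)^2\le C\sum_r(1+r)^2\frac{t^{2r}}{r!}\le Ct^4e^{t^2}.$$

Hence $\tau(m)\le C\log n$.

*Lower bound.* For $1\le j\le N-2$, the number $T_{2j+1}$ is the Gram determinant of the $\zeta^a$ with $|a|\le j$. It factors into an odd and an even part. The odd part is $f_{j,N-1-j}(t)$, by (5.1).

The even part is the $(j+1)$st leading minor of $e^{tA'}$. Here $A'$ is the adjacency matrix of a path with $N+1$ vertices whose two end edges have weight $\sqrt2$. Expanded over walks of $j+1$ particles, this minor increases with the weights. It is therefore at least $f_{j+1,N-j}(t)\ge f_{j,N-1-j}(t)$. Consequently,

$$e^{\tau(2j+1)}\ge\mathbb P\big(\mathrm{cr}(t)\le j,\ \mathrm{ne}(t)\le N-1-j\big)^2.$$

Take $j=k\pm R$. Both thresholds are then at least $j_0=\lfloor t-2n^{1/5}\rfloor$. Both events are decreasing in the Poisson process of arcs. By Harris's inequality, their joint probability is at least $\mathbb P(\mathrm{cr}(t)\le j_0)^2$. Moreover, (3.1) and $\det(I-H^2)=\det(I-H)\det(I+H)$ give

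$$\mathbb P(\mathrm{cr}(t)\le j_0)\ge e^{-\|H_{2j_0+2}(t)\|_1}\,\mathbb P(L(t)\le2j_0+1).$$

The trace norm is $O(n^{1/20})$, by Lemma 3.1 with $\Lambda=n^{1/30}$.

Löwe, Merkl and Rolles [15, Thm. 1.1] proved that, for fixed $x>0$,

$$\log\mathbb P\big(L_m\le2\sqrt m-xm^{1/5}\big)\sim-\frac{x^3}{12}m^{1/10}\qquad(m\to\infty).$$

Apply this with $x=5$ and $m=\lceil t^2\rceil+1$. The Poisson size is at most $m$ with probability at least $1/2$, and $L_m$ increases stochastically with $m$. So $\mathbb P(L(t)\le2j_0+1)\ge\exp(-Cn^{1/10})$. Altogether,

$$\tau(2k+1\pm2R)\ge-Cn^{1/10}.$$

*Conclusion.* By concavity, the two bounds force $\tau(m+1)-\tau(m)=O(n^{1/10}/R)$ for $|m-2k|\le R+2$. The second differences are then $O(n^{-1/10})$, and (5.2) gives the claim. ∎

### 5.3. Comparison with the free Jacobi matrix

Let $X^\circ$ be the matrix on $\ell^2(\mathbb Z)$ with ones next to the diagonal and zeros elsewhere. Let $\Pi$ project onto the coordinates $a\le k$. The next lemma is a quantitative form of the comparison principle of Breuer and Duits [8].

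**Lemma 5.2.** *Let $X$ be a finite real symmetric tridiagonal matrix with $\|X\|\le2$. Suppose that in all rows $a$ with $|a-k|\le R'$ its entries differ from those of $X^\circ$ by at most $\eta$, where $\eta\ge2^{-R'}$. Then, for complex $u$ with $\eta e^{11|u|}\le1$,*

$$\det(\Pi e^{uX}\Pi)=\exp\big(u\operatorname{tr}(\Pi X\Pi)+u^2/2\big)\,\big(1+O(\eta e^{11|u|})\big),$$

*where the determinant is taken on the range of $\Pi$.*

*Proof.* Extend $X$ by zeros to $\ell^2(\mathbb Z)$. Write $X=X_0+V$, where $V$ consists of the two entries linking $k$ and $k+1$. Then $X_0$ commutes with $\Pi$ and has norm at most $2$. Put

$$W=e^{-uX_0}e^{uX}=I+\int_0^ue^{-sX_0}Ve^{sX}\,ds,$$

so that $\det(\Pi W\Pi)=e^{-u\operatorname{tr}(\Pi X\Pi)}\det(\Pi e^{uX}\Pi)$. Define $X_0^\circ$ and $W^\circ$ from $X^\circ$ in the same way.

Let $\delta_i$ be the coordinate vector with $i=k$ or $i=k+1$. Then

$$\|(X^p-(X^\circ)^p)\delta_i\|\le C\eta4^p\qquad(p\ge0).$$

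For $p<R'$ this follows by telescoping, and for $p\ge R'$ from the norm bounds. The same holds for $X_0$ and $X_0^\circ$. Since $V$ is a multiple of $\delta_k\delta_{k+1}^{\mathsf T}+\delta_{k+1}\delta_k^{\mathsf T}$, summing the exponential series gives

$$\|W-W^\circ\|_1\le C\eta e^{7|u|}.$$

Let $S$ be the unilateral shift on the range of $\Pi$. Then

$$\Pi W^\circ\Pi=e^{-u(S+S^*)}e^{uS^*}e^{uS},$$

and the inverse of this operator has norm at most $e^{4|u|}$. The logarithmic derivative of its determinant is

$$\operatorname{tr}\big(e^{uS^*}Se^{-uS^*}-S\big)=u\operatorname{tr}[S^*,S]=u.$$

So $\det(\Pi W^\circ\Pi)=e^{u^2/2}$. The ratio of the two determinants is $\det(I+E)$ with $\|E\|_1\le C\eta e^{11|u|}$, which proves the lemma. ∎

*Proof of Theorem 5.1(b).* Let $t$ be real, as in Sect. 5.2. Orthonormalize the functions $\zeta^a-\zeta^{-a}$, $1\le a<N$, in $L^2(\mu_t)$, and call the result $\psi_a$. In this basis, multiplication by $\zeta+1/\zeta$ is a real symmetric tridiagonal matrix $X$ with $\|X\|\le2$. By (5.1),

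$$f_{k,l}(t+u)=f_{k,l}(t)\det(\Pi e^{uX}\Pi).$$

Put $\chi_a=\zeta^{-a}\phi_{2a}$. The function $\chi_a(\zeta)-\chi_a(1/\zeta)$ is orthogonal to $\zeta^b$ for $|b|<a$. Its coefficient of $\zeta^a$ is positive, and its squared norm is $2(1+\alpha_{2a-1})$. Hence

$$\psi_a=\frac{\chi_a(\zeta)-\chi_a(1/\zeta)}{\sqrt{2(1+\alpha_{2a-1})}}.$$

For $|a-k|\le R/3$, Lemma 5.1 and two steps of the recursion (5.2) give $\zeta^{\pm1}\chi_a=\chi_{a\pm1}+O(n^{-1/20})$ in $L^2(\mu_t)$. It follows that

$$(\zeta+1/\zeta)\psi_a=\psi_{a+1}+\psi_{a-1}+O(n^{-1/20}).$$

Lemma 5.2 therefore applies with $\eta=Cn^{-1/20}$ and $u=iy$, where $y$ is real and $|y|\le2(\log n)^{3/4}$. The trace in that lemma is real, so

$$\big|e^{-(t+iy)^2/2}f_{k,l}(t+iy)\big|=(1+o(1))\,\mathbb P\big(\mathrm{cr}(t)\le k,\ \mathrm{ne}(t)\le l\big).\qquad∎$$

## 6. The Covariance of Maximal Crossing and Nesting

**Theorem 6.1.** *For a uniform perfect matching of $\{1,\dots,2n\}$,*

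$$\operatorname{Cov}(\mathrm{cr}_n,\mathrm{ne}_n)=-\tfrac14+O_\prec(n^{-1/6}).$$

*Proof.* Let $\gamma=\mathbb E\,\mathrm{cr}(v)$, and let $t$ be real with $|t-v|\le2(\log n)^{3/4}$.

*The Poissonized moments.* Put $\Psi_m=\det(I-H_m)$. By (3.1) and Lemma 3.3, $\mathbb E\,\mathrm{cr}(t)$ differs negligibly from

$$k_+-\sum_{k=k_-}^{k_+-1}\Psi_{2k+2}(t).$$

Here and below, exceptional events are discarded by Cauchy–Schwarz, since $\mathrm{cr}$ and $\mathrm{ne}$ are at most the number of arcs. By Lemma 3.2, the derivative of the displayed function is

$$\sum_{k=k_-}^{k_+-1}\big(\Psi_{2k+4}-\Psi_{2k+2}+O_\prec(n^{-1/3})\big)=1+O_\prec(n^{-1/6}).$$

Write $t=\sqrt2\,w$, so that the mean number of arcs is $w^2$, and put $x=w-\sqrt n$. Integrating the derivative and using (1.2), we get

$$\mathbb E\big(\mathrm{cr}(t)-\gamma\big)=\sqrt2\,x+O_\prec(n^{-1/6}),\tag{6.1}$$

$$\mathbb E\big[(\mathrm{cr}(t)-\gamma)(\mathrm{ne}(t)-\gamma)\big]=\tfrac14+2x^2+O_\prec(n^{-1/6}).\tag{6.2}$$

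*De-Poissonization.* In the two random variables of (6.1) and (6.2), replace $\mathrm{cr}$ and $\mathrm{ne}$ by their maxima with $k_-$, and multiply by $\mathbf 1\{\mathrm{cr}\le k_+,\mathrm{ne}\le k_+\}$. By Lemma 3.3 this changes the expectations negligibly, both at size $n$ and in the Poissonized model.

The modified variables are linear combinations of the indicators $\mathbf 1\{\mathrm{cr}\le k,\mathrm{ne}\le l\}$ with $k_-\le k,l\le k_+$. The coefficients are polynomially bounded in $n$. By Thm. 5.1, their Poisson generating functions satisfy (I) and (O) of Thm. A.1; note that $(\operatorname{Im}t)^2/2=(\operatorname{Im}w)^2$. Formulae (6.1) and (6.2) give (R) with $\delta=1/6$. Hence

$$\mathbb E(\mathrm{cr}_n-\gamma)\prec n^{-1/6},\qquad \mathbb E\big[(\mathrm{cr}_n-\gamma)(\mathrm{ne}_n-\gamma)\big]=\tfrac14-\tfrac24+O_\prec(n^{-1/6}).$$

Since $\mathbb E\,\mathrm{ne}_n=\mathbb E\,\mathrm{cr}_n$, the theorem follows. ∎

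*Remark 6.1.* Let $\sigma_2^2\approx0.8132$ and $\sigma_1^2\approx1.6078$ be the variances of the GUE and GOE Tracy–Widom laws. With the convergence of moments in [1, 3], Thms. 4.1 and 6.1 give

$$\operatorname{Corr}(L_n,D_n)\sim-\frac{3}{4\sigma_2^2\,n^{1/3}},\qquad \operatorname{Corr}(\mathrm{cr}_n,\mathrm{ne}_n)\sim-\frac1{\sigma_1^2\,(2n)^{1/3}}.$$

For matchings the negative sign is thus established for all large $n$. We have not proved an analogue of Thm. 2.1 for them.

# Appendix

## A. Analytic De-Poissonization with a Real Error Term

The following variant of the Jacquet–Szpankowski theorem ([12]; see [6, Thm. A.1]) is written in the variable $w=\sqrt z$. It needs a polynomial bound only on a disk of logarithmic radius, and an approximation only on the real axis. This is what allows us to use (1.2) as it stands.

**Theorem A.1.** *Let $P$ be the entire Poisson generating function of a sequence $(a_m)$, which may depend on $n$ and on further parameters. Put $G(w)=P(w^2)$ and $Y=(\log n)^{3/4}$. Suppose that, for fixed $C$ and $0<\delta\le1/2$:*

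- **(I)** $|G(w)|\le n^C$ *for complex $w$ with* $|w-\sqrt n|\le Y$;
- **(O)** $|G(w)|\le n^Ce^{(\operatorname{Im}w)^2}$ *for* $|w|=\sqrt n$, $\operatorname{Re}w\ge0$;
- **(R)** $G(\sqrt n+x)=q(x)+O_\prec(n^{-\delta})$ *for real $|x|\le Y$, where $q(x)=q_0+q_1x+q_2x^2$ with $q_j\prec1$.*

*Then $a_n=q_0-q_2/4+O_\prec(n^{-\delta})$.*

*Proof.* Let $z=ne^{i\theta}$ and $w=\sqrt n\,e^{i\theta/2}$. Cauchy's formula reads

$$a_n=\int_{-\pi}^{\pi}G(w)\,\omega_n(\theta)\,d\theta,\qquad \omega_n(\theta)=\frac{n!}{2\pi}\frac{e^z}{z^n}.$$

By Stirling's formula,

$$|\omega_n|\le C\sqrt n\,e^{-n(1-\cos\theta)}=C\sqrt n\,e^{-2(\operatorname{Im}w)^2},$$

so that $\int|\omega_n|\,d\theta=O(1)$. The integrals of $1$, $z-n$ and $(z-n)^2$ against $\omega_n$ are $1$, $0$ and $-n$. Hence the integral of $\tilde q(z)=q\big((z-n)/(2\sqrt n)\big)$ is $q_0-q_2/4$. It remains to estimate the integral of $G-\tilde q$. Put $x=w-\sqrt n$ and $Y_1=(\log n)^{2/3}$.

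Where $|x|\ge Y_1$, we have $|\operatorname{Im}w|\ge Y_1/\sqrt2$. By (O), this part of the integral is negligible.

Where $|x|\le Y_1$, apply the two-constants theorem to $G(\sqrt n+x)-q(x)$ on the upper and lower half of the disk $|x|\le Y$. This function is $O_\prec(n^{-\delta})$ on the diameter by (R), and polynomially bounded on the semicircle by (I). Seen from a point with $|x|\le Y_1$, the semicircle has harmonic measure at most $\frac4\pi\arctan(Y_1/Y)=o(1)$. Therefore $G-q\prec n^{-\delta}$ at all such points.

Finally, $(z-n)/(2\sqrt n)=x+x^2/(2\sqrt n)$ shows that $q(x)-\tilde q(z)\prec n^{-1/2}$ there. Integration against $\omega_n$ completes the proof. ∎
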